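\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}

\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corollary*}{Corollary}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\T{\mathbb T}
\def\prob{\mathbf P}
\def\cprob{\mathbf Q}
\def\expect{\mathbf E}
\def\ind{\mathbf 1}
\def\pt{\partial_t}
\def\px{\partial_x}
\def\eps{\varepsilon}
\def\ba{\bar a}

\title{Eulerian Hydrodynamic Limit Beyond Shocks for Exchange
Dynamics with Several Conservation Laws}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
T\'oth and Valk\'o derived the Euler equations of a class of lattice gases with several conservation laws, up to the first shock. We remove the restriction on time for the models of that class in which particles of $n+1$ species, with distinct drifts, exchange places. Here $n$ is arbitrary, and $n=2$ gives the Leroux system. The initial profile is any measurable function, and \emph{no artificial viscosity} is added to the dynamics. We prove that the limiting system has \emph{exactly one entropy solution} and that the particle system converges to it. For positive initial densities the limit is given by a formula of Hopf--Lax type. We also show by an example that, in the full class of T\'oth and Valk\'o, the fluxes and the thermodynamic entropy do not determine the evolution after shocks.
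\end{abstract}

\section{Introduction}

We study one-dimensional, non-reversible lattice gases with several conserved quantities under Eulerian scaling. For a wide class of such models T\'oth and Valk\'o \cite{tv} proved that the thermodynamic entropy is a convex Lax entropy of the macroscopic equations. Using Yau's method \cite{yau}, they established the hydrodynamic limit for as long as the solution is smooth. For attractive systems with one conservation law the limit holds for all times \cite{rez}, but the coupling used there is not available for these models.

The closest result in the regime of shocks is due to Fritz and T\'oth \cite{ft}. They consider the three-state model whose Euler equations form the Leroux system. They modify it by adding symmetric exchanges at a rate much larger than $\sqrt N$, where $N$ is the size of the system. By compensated compactness they prove that limit points are entropy solutions, and they leave uniqueness open. The same model with any number of species was recently studied by Sch\"utz and Zahra \cite{sz}, who give its Riemann invariants and solve its Riemann problem. The equations are of Temple class. For strictly hyperbolic, genuinely nonlinear systems of this class, uniqueness of bounded solutions is known under a one-sided decay condition of Oleinik type \cite{bg}.

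We prove the hydrodynamic limit of these exchange models for all times, with the rates kept fixed. The number of species and the initial profile are arbitrary. Vanishing densities and points where strict hyperbolicity fails are allowed. As far as we know, this was open even for the three-state model. We also prove uniqueness of entropy solutions, which answers the question left in \cite{ft}.

The proof does not estimate the microscopic production of general Lax entropies, which is the step that requires added viscosity in \cite{ft}. We regard the integrated densities as a surface in $\R^{n+2}$. If a hyperplane contains no tangent plane allowed by the equation, then it can touch this surface only at a definite cost in Dirichlet form. This \emph{touching property}, together with the local inequality for the thermodynamic entropy, turns out to determine the limit.

Several ingredients are borrowed. The use of the Dirichlet form comes from \cite{gpv}. Our exponential weights are modelled on G\"artner's transform \cite{gartner}, and touching by test functions comes from the theory of viscosity solutions \cite{cl}. The exponential cost of entropy-violating shocks goes back to Jensen and Varadhan, see \cite{var}. Convergence of the specific entropy was proved for scalar models by Kosygina \cite{kos}. That one entropy can suffice for uniqueness is known for the Burgers equation, see \cite{dow}. The method of obtaining traces by blow-up is Vasseur's \cite{vas}. Talamini \cite{tal} extended it, by a half-plane Liouville theorem, to strictly hyperbolic, genuinely nonlinear $2\times2$ systems. Our Lemma \ref{lem:liouville} plays the same role under different hypotheses.

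The paper is organized in the following way. Section \ref{s:models} defines the models and section \ref{s:hdl} states the results. Section \ref{s:examples} treats the Leroux model and gives the example that rules out an extension to the whole class of \cite{tv}. Section \ref{s:micro} contains the probabilistic part of the proof and section \ref{s:pde} the analytic part. They are combined in section \ref{s:end}.

\section{Microscopic models}\label{s:models}

\subsection{State space, conserved quantities}

Fix $n\ge1$. A configuration is $\omega=(\omega_z)_{z\in\Z/N\Z}$ with $\omega_z\in\{0,\dots,n\}$, extended periodically to $\Z$. We call $\omega_z$ the species at site $z$. The number of particles of each species will be conserved, so there are $n$ independent conservation laws. Density vectors lie in the simplex
\[
\Delta:=\Big\{p\in[0,1]^{n+1}:\ \sum_ip_i=1\Big\}.
\]
The unit vectors of $\R^{n+1}$ are denoted by $e_0,\dots,e_n$.

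\subsection{Rate function, infinitesimal generator}

Let $\omega^z$ be obtained from $\omega$ by exchanging $\omega_z$ and $\omega_{z+1}$. This exchange has rate $c_z(\omega):=c(\omega_z,\omega_{z+1})\ge0$, where $c(i,i)=0$. The generator is
\[
\mathcal L^Nu(\omega)=\sum_{z\in\Z/N\Z}c_z(\omega)\big(u(\omega^z)-u(\omega)\big).
\]
The rates do not depend on $N$. We assume that
\begin{equation}\label{eq:rates}
c(i,j)-c(j,i)=a_i-a_j\qquad\text{for some }a_0<a_1<\dots<a_n.
\end{equation}

\noindent{\bf Remark:} Consider the models of \cite{tv} with $n+1$ spin values and $n$ conserved quantities, the largest possible number. Condition (A) of that paper forces all jumps to be exchanges. Condition (C) then holds automatically, and (D) is equivalent to the identity in (\ref{eq:rates}). Thus our only further assumption on these models is that the $a_i$ are distinct. It implies the irreducibility condition (B).

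\subsection{Fluxes, entropies}

The product measure with marginal $p\in\Delta$ is stationary. Under it the flux of species $i$ is
\[
f_i(p)=p_i(a_i-\ba),\qquad \ba=\ba(p):=\sum_ja_jp_j .
\]
The thermodynamic entropy and its flux are
\[
S(p)=\sum_ip_i\log p_i,\qquad F(p)=\sum_if_i(p)\log p_i-\ba .
\]
Both are continuous on $\Delta$.

Put $\mathcal A:=\{a_0,\dots,a_n\}$, $V:=a_n-a_0$ and $I_k:=(a_{k-1},a_k)$. For $b\in\R\setminus\mathcal A$ define two linear forms in $(\tau,m)\in\R\times\R^{n+1}$:
\[
G_b(\tau,m):=\tau+\sum_i\frac{m_i}{a_i-b},\qquad
K_b(\tau,m):=\partial_bG_b(\tau,m)=\sum_i\frac{m_i}{(a_i-b)^2}.
\]
If $m_l=0$, they are defined at $b=a_l$ by continuity. Write $g_b(p):=G_b(0,p)$ and $g_b'(p):=K_b(0,p)$. A direct computation gives
\begin{equation}\label{eq:GK}
G_b(1,-f(p))=(\ba-b)g_b,\qquad K_b(1,-f(p))=(\ba-b)g'_b-g_b .
\end{equation}
The function $b\mapsto g_b(p)$ is strictly increasing on $I_k$. Hence it has there the sign of $b-w_k$, for a unique $w_k=w_k(p)\in\overline{I_k}$. The $w_k$ are the Riemann invariants. With $A(b):=\prod_i(b-a_i)$ we have
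\begin{equation}\label{eq:W}
W_p(b):=-A(b)g_b(p)=\prod_{k=1}^n(b-w_k),\qquad W_p(a_i)=p_iA'(a_i).
\end{equation}
This is clear in the interior of $\Delta$ and extends by continuity. In particular $w_1,\dots,w_n$ determine $p$.

\section{The hydrodynamic limit}\label{s:hdl}

We shall show that under Eulerian scaling the densities evolve according to
\begin{equation}\label{eq:pde}
\pt p+\px f(p)=0 .
\end{equation}

\subsection{Notations}

The microscopic height $h(s,z)\in\Z^{n+1}$ at time $s$ is defined as follows. We set $h(0,0)=0$ and $h(s,z)-h(s,z-1)=e_{\omega_z(s)}$. An exchange $(i,j)\to(j,i)$ at the sites $z,z+1$ adds $e_j-e_i$ to the height at $z$ and at its periodic copies. Let
\[
H^N(t,x):=N^{-1}h(Nt,\lfloor Nx\rfloor).
\]
We fix an arbitrary $T>0$ and write $\|\cdot\|$ for the supremum norm on $[0,T]\times[0,1]$.

A \emph{height function} is a Lipschitz map $H(t,x)\in\R^{n+1}$ such that $\sum_iH_i=x$ and $p:=\px H\in\Delta$ a.e. It is a \emph{solution} if $\pt H=-f(p)$ a.e.; then $p$ is a weak solution of (\ref{eq:pde}). It is an \emph{entropy solution} if in addition, as distributions in the interior of the domain,
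\begin{align}
\pt S(p)+\px F(p)&\le0,\label{eq:S}\\
\pt|g_b(p)|+\px\big((b-\ba)|g_b(p)|\big)&\le0\qquad(b\notin\mathcal A).\label{eq:g}
\end{align}
These are Lax's inequalities for the convex entropies $S$ and $|g_b|$.

Given a measurable $p^0:\T=\R/\Z\to\Delta$, let $H^0(x):=\int_0^xp^0$. We say that $H$, defined on $[0,T]\times\R$, has \emph{initial profile} $p^0$ if
\[
H(0,\cdot)=H^0,\qquad H(t,x+1)=H(t,x)+H^0(1).
\]

\subsection{The main result}

\begin{theorem*}
Assume (\ref{eq:rates}), and let $p^0:\T\to\Delta$ be measurable.

\noindent(i) There is exactly one entropy solution $H$ with initial profile $p^0$.

\noindent(ii) If $H^N(0,\cdot)\to H^0$ uniformly on $[0,1]$ in probability, then $\|H^N-H\|\to0$ in probability. If moreover the initial configurations are deterministic, then for every $\eps>0$
\[
\limsup_{N\to\infty}N^{-1}\log\prob\big(\|H^N-H\|>\eps\big)<0 .
\]

\noindent(iii) Suppose that all $p^0_i$ are positive a.e., and let $t>0$. Then $H(t,x)$ is the only vector $m\in\R^{n+1}$ with $\sum_im_i=x$ and
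\begin{equation}\label{eq:HL}
t=\sup_{y\in\R}\ \inf_{a_{k-1}<b<a_k}\ \sum_{i=0}^n\frac{m_i-H_i^0(y)}{b-a_i},
\qquad k=1,\dots,n .
\end{equation}
\end{theorem*}

\noindent{\bf Remark:} The hypothesis of (ii) is just weak convergence of the initial empirical densities. No local equilibrium is assumed.

\begin{corollary*}
Under the hypothesis of (ii), with $p=\px H$, the following limits hold.

\noindent(i) For every $t\in[0,T]$, every species $i$ and every continuous $\varphi:\T\to\R$,
\[
\frac1N\sum_{z=1}^N\varphi(z/N)\,\ind\{\omega_z(Nt)=i\}
\ \overset{\prob}{\longrightarrow}\ \int_\T\varphi(x)p_i(t,x)\,dx .
\]
(ii) If $\mu^N_t$ is the law of $\omega(Nt)$, then
\[
\frac1N\sum_\omega\mu_t^N(\omega)\log\mu^N_t(\omega)\to\int_\T S(p(t,x))\,dx
\qquad\text{in }L^1([0,T]).
\]
\end{corollary*}

\section{Examples}\label{s:examples}

\subsection{The Leroux model}

The three-state model of \cite[section 4.1]{tv} has spins $\omega\in\{-1,0,1\}$. Up to relabelling it satisfies (\ref{eq:rates}), with $a_\omega=-\omega$. Let $\rho$ be the density of zeros and $u$ the mean spin. Then (\ref{eq:pde}) reads
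\[
\pt\rho+\px(\rho u)=0,\qquad \pt u+\px(\rho+u^2)=0 .
\]
The Theorem applies for all values of the free rate parameters, including the totally asymmetric case. It allows all data in the closed triangle $\rho\ge0$, $\rho+|u|\le1$.

\subsection{Two models with the same equation and different limits}

One might hope that every model of \cite{tv} converges for all times to a solution selected by its fluxes and its thermodynamic entropy. This is false.

\begin{proposition}\label{prop:counter}
There are two models with two conservation laws, satisfying conditions (A)--(D) of \cite{tv}, with the following properties. They have the same stationary product measures and the same fluxes. Started from the same local equilibrium with a suitable smooth profile, their empirical densities do not converge to a common limit.
\end{proposition}

\begin{proof}
It is enough to give an example with one conserved quantity, and then to add an independent exclusion process as a second lane. Let $\omega_z\in\{0,1,2\}$ be an occupation number. For $M\in\{0,1\}$ take the rates
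\[
\begin{array}{llll}
10\to01:\ 2M,& 11\to02:\ 1+M,& 20\to11:\ 4+4M,& 21\to12:\ 5+2M,\\
01\to10:\ 1+2M,& 11\to20:\ M,& 02\to11:\ 4M,& 12\to21:\ 2M .
\end{array}
\]
Condition (A) is clear, (C) holds with the binomial laws $\mathrm{Bin}(2,\rho)$, and (D) reduces to $-1+5=4$. Every nearest-neighbour particle jump is allowed in at least one direction, and there is a stationary measure of full support. This gives (B). For both values of $M$ the flux is $2\rho(1-\rho)(6\rho-1)$. At $\rho=1/12$ it equals $-11/144$.

Take a smooth profile equal to $0$ on $[-1/4,-\eps]$ and to $2$ on $[0,1/4]$, where $\eps<1/16$. Let $NY_N$ be the number of particles in $[-N/8,0]$ at time $Nt_0$. Here $t_0>0$ is small and independent of $\eps$. By finite speed of propagation we may work on $\Z$, with only zeros to the left of $-\eps N$ and only twos to the right of the origin.

If $M=0$, the block of twos never moves. So $Y_N\le2\eps+o(1)$.

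If $M=1$, each jump rate is nondecreasing in the occupation of the departure site and nonincreasing in that of the arrival site. The basic coupling therefore preserves the order of the particle heights. The initial height is at least that of the stationary process with $\rho=1/12$, minus $2\eps N+O(1)$. Comparing heights at the origin gives $\liminf\expect Y_N\ge11t_0/144-2\eps$. For small $\eps$ this exceeds $2\eps$.
\end{proof}

Some restriction on the models is thus necessary. We do not claim that (\ref{eq:rates}) is the weakest one. Exchange models with coinciding $a_i$, and the bricklayer models of \cite{tv}, are not covered here.

\section{Proof: the particle system}\label{s:micro}

We first define the notion of admissibility that links the two halves of the proof. In subsection \ref{ss:first} we condition the process on a macroscopic trajectory. The remaining subsections show that this trajectory is admissible.

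\subsection{The touching property}

For a height function $H$ write $X(t,x):=(t,H(t,x))\in\R^{n+2}$. Let $B_r(P)$ be the closed square of side $2r$ centred at $P$. A linear form $L$ on $\R^{n+2}$ is \emph{transversal} if there is no $p\in\Delta$ with
\[
L(0,p)=L(1,-f(p))=0 .
\]
Let $D$ be a Radon measure on an open set $U$. The pair $(H,D)$ has the \emph{touching property} in $U$ if for every transversal $L$ there is $\eta>0$ such that
\begin{equation}\label{eq:touch}
\max_{Q\in B_r(P)}L\big(X(Q)-X(P)\big)<\eta r
\quad\Longrightarrow\quad D(B_r(P))\ge\eta r
\end{equation}
whenever $B_r(P)\subset U$ and $r\le1/4$. The pair is \emph{admissible} if (\ref{eq:S}) holds as well. We call $H$ admissible if this is so for some $D$, in the interior of the domain of $H$.

\begin{lemma}\label{lem:sol}
(a) Let $p\in\Delta$ and $J\in\R^{n+1}$ with $\sum_iJ_i=0$. If
$|G_b(1,-J)|\le C(1+|b|)|g_b(p)|$ for all $b\notin\mathcal A$, then $J=f(p)$.

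\noindent(b) A height function with the touching property is a solution.
\end{lemma}

\begin{proof}
(a) The polynomial $A(b)G_b(1,-J)$ is monic of degree $n+1$. On $\R$ its modulus is at most $C(1+|b|)|W_p(b)|$. All roots of $W_p$ are real, so the polynomial equals $(b-\beta)W_p(b)$ for some $\beta$. Evaluation at $a_i$ gives $J_i=(a_i-\beta)p_i$. Summing over $i$ gives $\beta=\ba$.

(b) At a.e.\ point $P$ the function $H$ is differentiable and $D(B_r(P))=o(r)$. Put $p=\px H(P)$ and $J=-\pt H(P)$. The form
\[
L(\tau,m):=G_b(\tau,m)-g_b(p)\sum_im_i-G_b(1,-J)\,\tau
\]
vanishes at $(0,p)$ and at $(1,-J)$. By (\ref{eq:touch}) it is not transversal. So there is $p'\in\Delta$ with $g_b(p')=g_b(p)$ and, by (\ref{eq:GK}), $G_b(1,-J)=(\ba(p')-b)g_b(p)$. Now apply (a).
\end{proof}

\subsection{First transformations}\label{ss:first}

In this section the initial distributions are arbitrary. Let $\mathcal K$ be the compact set of height functions on $[0,T]\times\R$ such that $H(0,0)=0$, $|\pt H_i|\le2\max c$, and $H(t,x+1)-H(t,x)$ is constant. The exchanges across a bond are dominated by a Poisson process of rate $\max c$. Interpolating $H^N$ on a fine time grid and using a union bound, we get for each $\delta>0$
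\begin{equation}\label{eq:tight}
\limsup_N N^{-1}\log\prob\big(\mathrm{dist}(H^N,\mathcal K)>\delta\big)<0 .
\end{equation}
Call $H\in\mathcal K$ \emph{attainable} if for every $\delta>0$
\[
\limsup_NN^{-1}\log\prob\big(\|H^N-H\|<\delta\big)=0 .
\]

\begin{proposition}\label{prop:micro}
Every attainable height function is admissible.
\end{proposition}

Fix an attainable $H$. Along a subsequence there are $\delta_N\to0$ such that the events $\mathcal E_N:=\{\|H^N-H\|<\delta_N\}$ have probability $e^{-o(N)}$. For the rest of this section $\expect$ denotes expectation under $\cprob:=\prob(\,\cdot\,|\mathcal E_N)$, and $\mu_s$ is the law of $\omega(s)$ under $\cprob$. For fixed $N$ this law is Lipschitz in $s$. We pass to further subsequences freely.

Let $\Phi(s,h)$ be Lipschitz in $s$. Let $\nabla_z\Phi$ be its increment under the exchange at $z,z+1$, and assume that these increments are bounded. Then
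\begin{equation}\label{eq:basic}
\expect\Big[\Phi(s,h(s))\Big|_{s_1}^{s_2}-\int_{s_1}^{s_2}\partial_s\Phi\,ds\Big]
\le\int_{s_1}^{s_2}\expect\sum_zc_z\big(e^{\nabla_z\Phi}-1\big)\,ds+o(N),
\end{equation}
with an error independent of $\Phi$. Indeed, let $\mathcal M$ be the difference of the two random variables whose expectations are compared. Then $e^{\mathcal M}$ is the usual exponential martingale, so its $\prob$-mean is at most one. By Jensen's inequality, $\expect\mathcal M\le-\log\prob(\mathcal E_N)$.

Define
\[
d_z(s):=\sum_\omega\Big(\sqrt{\mu_s(\omega^z)}-\sqrt{\mu_s(\omega)}\Big)^2 .
\]
Take $\Phi=\frac12\log(\mu_s(\omega)+\delta)$ in (\ref{eq:basic}) and let $\delta\to0$. The time integral of $\expect\partial_s\Phi$ is the increment of $-\frac\delta2\sum_\omega\log(\mu_s(\omega)+\delta)$, which tends to zero. So the limit of the left side is at least $-\frac N2\log(n+1)$. In the limit, the integrand on the right is at most
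\[
\sum_{z,\omega}c_z(\omega)\Big(\sqrt{\mu_s(\omega)\mu_s(\omega^z)}-\mu_s(\omega)\Big)
=-\frac12\sum_{z,\omega}c_z(\omega)\Big(\sqrt{\mu_s(\omega^z)}-\sqrt{\mu_s(\omega)}\Big)^2 .
\]
The equality holds because
\begin{equation}\label{eq:tele}
c_z(\omega^z)-c_z(\omega)=a_{\omega_{z+1}}-a_{\omega_z}
\end{equation}
sums to zero over the torus. Since $c(i,j)+c(j,i)>0$ for $i\ne j$, we obtain
\begin{equation}\label{eq:dir}
\int_0^{NT}\sum_{z=1}^Nd_z(s)\,ds\le CN .
\end{equation}
Hence we may assume that the measures
\[
D_N(B):=\frac1N\sum_{z\in\Z}\int_0^{NT}d_z(s)\,\ind\{(s/N,z/N)\in B\}\,ds
\]
converge vaguely to a Radon measure $D$. Finally, by the Schwarz inequality, any function $u$ satisfies at time $s$
\begin{equation}\label{eq:swap}
\big|\expect[u(\omega^z)-u(\omega)]\big|
\le\sqrt{d_z}\,\Big(\sqrt{\expect u(\omega)^2}+\sqrt{\expect u(\omega^z)^2}\Big).
\end{equation}

\subsection{A one-block estimate at the maximum}

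\begin{lemma}\label{lem:touch}
The pair $(H,D)$ has the touching property in $(0,T)\times\R$.
\end{lemma}

\begin{proof}
Let $L(\tau,m)=\theta_*\tau+\theta\cdot m$ be transversal. Constants below depend only on $L$ and the rates. On the compact convex set $\{p\in\Delta:\theta\cdot p=0\}$ the function $L(1,-f(p))$ has a constant sign $\varsigma\in\{\pm1\}$. If the set is empty, take $\varsigma=1$. By compactness there are $C_1,c_1>0$ such that
\[
\psi(i,j):=\varsigma\big(\theta_*+c(i,j)(\theta_j-\theta_i)\big)+C_1\theta_i\theta_j
\]
satisfies
\begin{equation}\label{eq:psi}
\sum_{i,j}\psi(i,j)p_ip_j=\varsigma L(1,-f(p))+C_1(\theta\cdot p)^2\ge c_1
\qquad(p\in\Delta).
\end{equation}

Assume the hypothesis of (\ref{eq:touch}) at $P=(t_0,x_0)$. We shall choose a large integer $\ell$, then a small $\kappa\in(0,1)$, then $\eta\le\kappa/8$, all independent of $P$ and $r$. Put
\[
M(t):=\max_{|x-x_0|\le r/2}\Big\{L\big(X(t,x)-X(P)\big)-\kappa|x-x_0|\Big\}.
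\]
This function is $C_2$-Lipschitz for some $C_2\ge1$, and $M(t_0)\ge0$. Let $\tau:=\kappa r/(4C_2)$. For $|t-t_0|\le\tau$ we have $-\kappa r/4\le M(t)<\eta r$, while the expression in braces is below $-3\kappa r/8$ at $x=x_0\pm r/2$. Only such times are considered below.

For $|z-Nx_0|\le Nr/2$ define the weights
\[
\nu_z:=Z^{-1}\exp\big\{\kappa\,\theta\cdot h(z)-\kappa^2|z-Nx_0|\big\},
\]
where $Z$ makes their sum one. Put $\nu_z=0$ for other $z$. The weights depend on $\omega$ only. On $\mathcal E_N$ they are exponentially small in $N$ at the two ends of the window. Neighbouring weights in the window have ratio $e^{O(\kappa)}$, so $\nu_z\le C\kappa$ for large $N$. The exchange at $y,y+1$ changes at most one term of $Z$, by a factor $e^{O(\kappa)}$. Therefore
\[
|\nu_z(\omega^y)-\nu_z(\omega)|\le C\big(\kappa^2+\kappa\ind\{y=z\}\big)\nu_z(\omega).
\]
Let $d:=\sum_{|z-Nx_0|\le Nr}d_z$. Suppose $|u_z|\le1$ and $0\le k\le\ell$. Apply (\ref{eq:swap}) to $\nu_zu_z$, sum over $z$, and use $\sum_z\nu_z^2\le1$. This gives
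\begin{equation}\label{eq:wswap}
\Big|\expect\sum_z\nu_z\big(u_z(\omega^{z+k})-u_z(\omega)\big)\Big|
\le C\big(\sqrt d+\kappa^2+\kappa\ind\{k=0\}\big).
\end{equation}

We draw two consequences. First, at most $2\ell$ exchanges move the pair of sites $(z,z+1)$ to any given ordered pair of distinct sites in $\{z,\dots,z+\ell-1\}$. Average over these pairs, and apply (\ref{eq:psi}) to the empirical distribution of the block. We get
\begin{equation}\label{eq:ob1}
\expect\sum_z\nu_z\psi(\omega_z,\omega_{z+1})\ge c_1-C\big(\ell^{-1}+\ell\kappa+\ell\sqrt d\big).
\end{equation}
Second, inside the window $\nu_z-\nu_{z-1}=\kappa\theta_{\omega_z}\nu_z+O(\kappa^2\nu_z)$. Summation by parts yields
\[
\kappa\sum_z\nu_z\theta_{\omega_z}\theta_{\omega_{z+1}}
=\sum_z\nu_z(\theta_{\omega_{z+1}}-\theta_{\omega_{z+2}})+O(\kappa^2)+o(1).
\]
Using (\ref{eq:wswap}) with $k=1$, we find
\begin{equation}\label{eq:ob2}
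\expect\sum_z\nu_z\theta_{\omega_z}\theta_{\omega_{z+1}}\le C\big(\kappa+\kappa^{-1}\sqrt d\big)+o(1).
\end{equation}

Now apply (\ref{eq:basic}) to $\Phi=-\varsigma\log Z$, on the time interval with endpoints $Nt_0$ and $N(t_0+\varsigma\tau)$. Here
\[
e^{\nabla_z\Phi}-1=-\varsigma\kappa\nu_z(\theta_{\omega_{z+1}}-\theta_{\omega_z})+O(\kappa^2\nu_z).
\]
Moreover $\theta_*t+(\kappa N)^{-1}\log Z(Nt)\to M(t)+L(X(P))$ uniformly on $\mathcal E_N$. Divide by $\kappa N$, insert (\ref{eq:ob1}) and (\ref{eq:ob2}), and let $N\to\infty$:
\[
\eta r>M(t_0+\varsigma\tau)-M(t_0)
\ge\tau\big(c_1-C\ell^{-1}-C\ell\kappa\big)-C(\ell+\kappa^{-1})\sqrt{\tau D(B_r(P))}.
\]
Choose $\ell$ and $\kappa$ so that the first bracket is at least $c_1/2$. If $\eta\le c_1\kappa/(16C_2)$, then $\eta r\le c_1\tau/4$. So $D(B_r(P))$ is at least a fixed positive multiple of $r$. Decreasing $\eta$ once more proves (\ref{eq:touch}).
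\end{proof}

By Lemma \ref{lem:sol}, $H$ is a solution. We write $p=\px H$.

\subsection{Local equilibrium}

In this subsection $z=\lfloor Nx\rfloor$ and $s=Nt$. Let $q^-_z$ be the conditional law of $\omega_z$ under $\mu_s$, given the $N-\lceil\sqrt N\rceil$ sites to its left. Define $q^+_z$ in the same way with the sites to its right.

\begin{lemma}\label{lem:le}
$\expect|q_z^\pm-p(t,x)|\to0$ in $L^1([0,T]\times\T)$.
\end{lemma}

\begin{proof}
By (\ref{eq:dir}), $\sqrt{d_z(s)}\to0$ in $L^1(dt\,dx)$. So by (\ref{eq:swap}), a fixed number of exchanges near $z$ changes the expectation of a bounded function by $o(1)$ in $L^1$.

Let $\pi_{ij}(t,x)$ be a weak$^*$ limit of $\cprob(\omega_z(s)=i,\ \omega_{z+1}(s)=j)$. Then $\pi_{ij}=\pi_{ji}$ and $\sum_i\pi_{ij}=p_j$. Put $J_j:=\sum_l(a_j-a_l)\pi_{jl}$. Let $\varphi$ be smooth, with small support in $(0,T)\times\R$, and let $i\ne j$. Apply (\ref{eq:basic}) to the functions
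\[
\pm\frac1N\sum_y\varphi\Big(\frac sN,\frac yN\Big)h_j(y),\qquad
\pm\frac1N\sum_y\varphi\Big(\frac sN,\frac yN\Big)\ind\{\omega_y=j\}\,h_i(y).
\]
Their increments are $O(1/N)$, so the exponential can be linearized. (Heights may be truncated outside $\mathcal E_N$.) The first pair gives $J_j=-\pt H_j=f_j(p)$.

The second sum changes by $N^{-1}(H_i\px\varphi+\varphi\ind\{l=i\}+o(1))$ under an exchange $(j,l)\to(l,j)$ with $l\neq j$. Under the reverse exchange it changes by the opposite amount. Hence
\[
\iint\Big(p_jH_i\,\pt\varphi+f_jH_i\,\px\varphi+(a_j-a_i)\pi_{ij}\,\varphi\Big)\,dt\,dx=0 .
\]
On the other hand, since $H$ is a solution,
\[
\pt(p_jH_i)+\px(f_jH_i)=p_if_j-p_jf_i=(a_j-a_i)p_ip_j .
\]
Thus $\pi_{ij}=p_ip_j$ for $i\ne j$. By $\sum_i\pi_{ij}=p_j$, the same holds for $i=j$.

Let $p^\ell_z$ be the empirical distribution of $\omega_z,\dots,\omega_{z+\ell-1}$. Then $\expect p_z^\ell(j)$ converges weakly to $p_j$. The weak limits of $\expect p^\ell_z(j)^2$ are $\pi_{jj}+O(1/\ell)$. Therefore
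\[
\limsup_N\iint\expect|p_z^\ell-p(t,x)|^2\,dt\,dx\le C/\ell .
\]
The function $u:=\mathrm{sgn}(q_z^-(j)-p_j(t,x))$ is not affected by exchanges inside the block. So
\[
\expect|q^-_z(j)-p_j|=\expect\big[u\,(\ind\{\omega_z=j\}-p_j)\big]
=\expect\big[u\,(p^\ell_z(j)-p_j)\big]+o(1)
\]
in $L^1$. Let $\ell\to\infty$. The proof for $q^+_z$ is symmetric.
\end{proof}

By Jensen's inequality the conclusion remains true if we condition on fewer of these sites. It also holds with $z\pm1$ in place of $z$. Along a subsequence, these limits hold for a.e.\ $(t,x)$.

\subsection{The entropy inequality}

We prove (\ref{eq:S}) integrated over almost every rectangle $[t_1,t_2]\times[x_1,x_2]$ of width less than $1/4$. This implies (\ref{eq:S}).

Let $z_k=\lfloor Nx_k\rfloor$ and $\Lambda=\{z_1,\dots,z_2\}$. Let $\mu_s^\Lambda$ be the marginal of $\mu_s$ on $\Lambda$. For smooth $\vartheta^1,\vartheta^2:[t_1,t_2]\to\R^{n+1}$, apply (\ref{eq:basic}) to
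\[
\Phi=\log\big(\mu_s^\Lambda(\omega)+\delta\big)-\vartheta^2(s/N)\cdot h(z_2)+\vartheta^1(s/N)\cdot h(z_1-1).
\]
Let $\delta\to0$ as before, and divide by $N$. By the chain rule for entropy and Lemma \ref{lem:le}, the left side converges to
\begin{equation}\label{eq:lhs}
\int_{x_1}^{x_2}S(p(t,x))\,dx\,\Big|_{t_1}^{t_2}
+\int_{t_1}^{t_2}\Big(\vartheta^2\cdot f(p(t,x_2))-\vartheta^1\cdot f(p(t,x_1))\Big)dt .
\end{equation}

On the right side, the bonds inside $\Lambda$ contribute at each time at most
\[
\sum_{z=z_1}^{z_2-1}\sum_\omega c_z(\omega)\big(\mu^\Lambda_s(\omega^z)-\mu_s^\Lambda(\omega)\big)
=\expect\big[a_{\omega_{z_2}}-a_{\omega_{z_1}}\big],
\]
by (\ref{eq:tele}). This tends to $\ba(p(t,x_2))-\ba(p(t,x_1))$.

Next consider the bond $(z_2,z_2+1)$. Let $q$ be the conditional law of $\omega_{z_2}$ given the rest of $\Lambda$. Let $q^i$ be that of $\omega_{z_2+1}$ given the same sites and $\omega_{z_2}=i$, with $q^i=0$ if $q(i)=0$. This bond contributes at most
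\[
\sum_{i,j}c(i,j)\,\expect\Big[q^i(j)\Big(q(j)e^{\vartheta^2_i-\vartheta^2_j}-q(i)\Big)\Big].
\]
Write $p=p(t,x_2)$. By Lemma \ref{lem:le}, $q\to p$ in probability, and $q^i\to p$ in probability whenever $p_i>0$. The upper limit of the contribution is therefore at most
\begin{equation}\label{eq:bd}
\sum_{i:\,p_i>0}\sum_jc(i,j)\,p_j\Big(p_je^{\vartheta^2_i-\vartheta^2_j}-p_i\Big)
+\sum_{i:\,p_i=0}\sum_jc(i,j)\,p_je^{\vartheta^2_i-\vartheta^2_j}.
\end{equation}
The bond $(z_1-1,z_1)$ gives the same expression with $c(j,i)$, $\vartheta^1$ and $p(t,x_1)$.

Now let $\vartheta_i^k(t)\to\log(p_i(t,x_k)+\eps)$ boundedly a.e., and then let $\eps\to0$. Both boundary expressions tend to zero boundedly. Also $\vartheta^k\cdot f\to\sum_if_i\log p_i$ boundedly. With (\ref{eq:lhs}) we arrive at
\[
\int_{x_1}^{x_2}S(p)\,dx\,\Big|_{t_1}^{t_2}+\int_{t_1}^{t_2}F(p)\,dt\,\Big|_{x_1}^{x_2}\le0 .
\]
This completes the proof of Proposition \ref{prop:micro}.

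\section{Proof: the partial differential equation}\label{s:pde}

This section is deterministic. Its two results are the following.

\begin{proposition}\label{prop:unique}
There is at most one admissible height function with a given initial profile.
\end{proposition}

\begin{proposition}\label{prop:lax}
For every initial profile there is an entropy solution. Every entropy solution is admissible.
\end{proposition}

\subsection{Compactness, blow-ups}

We use two classical facts, see \cite[chapter 9]{serre}.

\emph{The div--curl lemma.} Suppose that $(u^m,q^m)$ and $(\tilde u^m,\tilde q^m)$ converge weak$^*$ in $L^\infty$ to $(u,q)$ and $(\tilde u,\tilde q)$. Suppose also that $\pt u^m+\px q^m$ and $\pt\tilde u^m+\px\tilde q^m$ are precompact in $W^{-1,2}_{\rm loc}$. Then $u^m\tilde q^m-\tilde u^mq^m\rightharpoonup u\tilde q-\tilde uq$.

\emph{Murat's lemma.} Suppose that a sequence bounded in $W^{-1,\infty}$ is the sum of a sequence precompact in $W^{-1,2}_{\rm loc}$ and a locally bounded sequence of measures. Then it is precompact in $W^{-1,2}_{\rm loc}$.

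For $n=2$, case (b) of the next lemma is \cite[Lemma 1]{ft}.

\begin{lemma}\label{lem:comp}
Let $p^m\rightharpoonup p$ be $\Delta$-valued, with $\pt p^m+\px f(p^m)$ precompact in $W^{-1,2}_{\rm loc}$. Assume one of the following:
\begin{enumerate}[(a)]
\item $f(p^m)\rightharpoonup f(p)$;
\item for each $b\notin\mathcal A$, the left side of (\ref{eq:g}) evaluated at $p^m$ is precompact in $W^{-1,2}_{\rm loc}$.
\end{enumerate}
Then $p^m\to p$ in $L^1_{\rm loc}$.
\end{lemma}

\begin{proof}
In case (a), use $p_if_j-p_jf_i=(a_j-a_i)p_ip_j$. The div--curl lemma gives $p_i^mp_j^m\rightharpoonup p_ip_j$ for $i\ne j$. Summing over $j\ne i$ gives $(p^m_i)^2\rightharpoonup p_i^2$, hence strong convergence.

In case (b), denote subsequential weak limits by $\langle\cdot\rangle$. The div--curl lemma gives
\[
g_b(p)\,\big\langle(b-\ba)|g_b|\big\rangle=\big\langle|g_b|\big\rangle\,\big\langle(b-\ba)g_b\big\rangle .
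\]
By (\ref{eq:GK}) it follows that $|G_b(1,-\langle f\rangle)|\le C(1+|b|)|g_b(p)|$. Lemma \ref{lem:sol}(a) reduces this case to (a).
\end{proof}

Let $(H,D)$ be admissible, and suppose $D(B_r(P))=O(r)$. A \emph{blow-up} at $P$ is a limit, along a sequence $\rho\to0$, of
\[
H_\rho(Q):=\rho^{-1}\big(H(P+\rho Q)-H(P)\big),\qquad D_\rho(B):=\rho^{-1}D(P+\rho B).
\]
The convergence is locally uniform for $H_\rho$ and vague for $D_\rho$. Blow-ups exist by compactness.

\begin{lemma}\label{lem:blow}
(a) Every blow-up is admissible in $\R^2$.

\noindent(b) Let $\gamma$ be a Borel function on a Borel set of times, with graph in the interior of the domain. For a.e.\ $t$ in that set, blow-ups at $(t,\gamma(t))$ exist, and every point in the support of the limit measure is a limit point of the rescaled graphs.
\end{lemma}

\begin{proof}
(a) The hypothesis of (\ref{eq:touch}) is a strict inequality, and the squares are closed. So the touching property passes to the limit with the same $\eta$. By Lemma \ref{lem:sol} the limit is a solution. Lemma \ref{lem:comp}(a) then gives strong convergence of the densities, and (\ref{eq:S}) passes to the limit.

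(b) Let $\nu$ be the image of Lebesgue measure under $t\mapsto(t,\gamma(t))$. Then $\nu(B_r)\le2r$. The restriction of $D$ to the complement of the graph is singular with respect to $\nu$. By Besicovitch's differentiation theorem, at $\nu$-a.e.\ point we have $D(B_r)=O(r)$ and $D(B_r\setminus\mathrm{graph}\,\gamma)=o(r)$.
\end{proof}

\subsection{A Liouville theorem}

Let $H$ be a solution on $[0,T]\times\R$ or on $\R^2$, and fix $b\notin\mathcal A$. Let $k_-$ and $k_+$ be the least and the greatest of the numbers $(a_i-b)^{-2}$. Then $k_-\le g'_b\le k_+$. Thus
\[
(t,x)\mapsto(t,\zeta),\qquad\zeta:=K_b(X(t,x)),
\]
is a bi-Lipschitz change of variables. Write $G_b(X)=\Gamma(t,\zeta)$. From (\ref{eq:GK}) we get $\Gamma_\zeta=g_b/g'_b$ and
\begin{equation}\label{eq:HJ}
\Gamma_t=g_b^2/g_b'=g_b'\,\Gamma_\zeta^2\qquad\text{a.e.}
\end{equation}
The inequality $\Gamma_t\ge k_-\Gamma_\zeta^2$ is preserved by mollification. Integrating along a segment gives
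\begin{equation}\label{eq:harnack}
\Gamma(t,\zeta)-\Gamma(s,\zeta')\ge-\frac{(\zeta-\zeta')^2}{4k_-(t-s)}\qquad(s<t).
\end{equation}
In particular, $\Gamma$ is nondecreasing in $t$. If $H$ is defined on $\R^2$ and $\Gamma$ is constant on a whole line $\zeta=\zeta_0$, then (\ref{eq:harnack}) with $t-s\to\infty$ shows that $\Gamma$ is constant.

We also record a consequence of (\ref{eq:W}).
\begin{quote}
($*$) Suppose that, for a dense set of $b$, the function $g_b(p)$ is either a.e.\ nonnegative or a.e.\ nonpositive in $U$. Then $p$ is constant in $U$.
\end{quote}
Indeed, for such $b\in I_k$ we have $w_k\le b$ a.e.\ or $w_k\ge b$ a.e. So each $w_k$ is constant.

\begin{lemma}\label{lem:liouville}
Let $(H,D)$ be admissible in $\R^2$. Let $U$ be either $\R^2$, or an open half-plane bounded by a line $x=\sigma t$ on which $H$ is linear. If $D(U)=0$, then $p$ is constant in $U$.
\end{lemma}

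\begin{proof}
Fix $b\notin\mathcal A$. In the coordinates $(t,\zeta)$ the set $U$ is again the plane or a half-plane.

\emph{Step 1.} Suppose $\phi\in C^1$ and $\Gamma-\phi$ has a local extremum at a point of $U$. Consider the form $L(\tau,m)=G_b(\tau,m)-\phi_\zeta K_b(\tau,m)-\phi_t\tau$, with the derivatives taken at that point. By (\ref{eq:touch}) applied to $L$ or $-L$, it is not transversal. By (\ref{eq:GK}) this means that, for some $p'\in\Delta$, $g_b(p')=\phi_\zeta g'_b(p')$ and $\phi_t=\phi_\zeta g_b(p')$. Hence at that point
\begin{equation}\label{eq:visc}
\phi_t\le k_+\phi_\zeta^2 .
\end{equation}

\emph{Step 2.} Let $(t_0,\zeta_0)\in U$ and $C>0$. Suppose that
\[
\Gamma(t_0,\zeta)\le\Gamma(t_0,\zeta_0)+C(\zeta-\zeta_0)^2\quad\text{near }\zeta_0 .
\]
We claim that $\Gamma(\cdot,\zeta_0)$ is constant on some interval $[t_0-\tau,t_0]$.

Translate so that $t_0=\zeta_0=\Gamma(t_0,\zeta_0)=0$. Take a small box $[-\tau,0]\times[-\rho,\rho]\subset U$. By monotonicity in $t$, $\Gamma\le C\zeta^2$ in the box. Take $\tau$ so small that the solution of $\chi'=4k_+\chi^2$, $\chi(-\tau)=2C$, exists on $[-\tau,0]$.

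Suppose $\Gamma(-\tau,0)<0$. Then there is $\eps>0$ such that, for all $\eps'>0$,
\[
\Gamma\le\phi:=-\eps+\eps'/|t|+\chi(t)\zeta^2
\]
on the sides $t=-\tau$ and $\zeta=\pm\rho$. Since $\phi_t>k_+\phi_\zeta^2$, (\ref{eq:visc}) shows that $\Gamma-\phi$ has no interior maximum. So $\Gamma\le\phi$ in the box. Letting $\eps'\to0$ and then $t\to0$ gives $\Gamma(0,0)\le-\eps$. This contradiction proves the claim.

Both (\ref{eq:harnack}) and Step 1 are invariant under $(t,\Gamma)\mapsto(-t,-\Gamma)$. So a quadratic lower bound at $(t_0,\zeta_0)$ implies that $\Gamma(\cdot,\zeta_0)$ is constant on some interval $[t_0,t_0+\tau]$.

\emph{Step 3.} Suppose that $\Gamma(t_0,\cdot)$ has a local extremum at $\zeta_0$, with $(t_0,\zeta_0)\in U$. By Step 2, $\Gamma$ equals a constant $\Gamma_0$ on a segment of the line $\zeta=\zeta_0$. By (\ref{eq:harnack}), a quadratic upper bound holds at the earlier end of any such segment, and a quadratic lower bound at the later end. So, by Step 2 again, $\Gamma=\Gamma_0$ on the whole intersection of this line with $U$.

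If the intersection is the full line, then $\Gamma$ is constant and $g_b(p)=0$ a.e. Otherwise the line meets $\partial U$. Near the meeting point, (\ref{eq:harnack}) bounds $\Gamma-\Gamma_0$ from one side by a multiple of $(\zeta-\zeta_0)^2$. But $\Gamma$ and $\zeta$ are linear on $\partial U$. So the slope $G_b(X(1,\sigma))$ of $\Gamma$ along $\partial U$ vanishes. This happens for only finitely many $b$.

For every other $b$, either $g_b(p)=0$ a.e., or $G_b(X(t,\cdot))$ is strictly monotone in $U$ for each $t$. By continuity the direction does not depend on $t$. Now ($*$) applies.
\end{proof}

\subsection{Shocks}

\begin{lemma}\label{lem:shock}
Let $p=p^\pm$ on $\{\pm(x-\sigma t)>0\}$ be a weak solution of (\ref{eq:pde}) satisfying (\ref{eq:S}). Put $\beta^\pm:=\sigma+\ba(p^\pm)$. Then $\beta^-\le\beta^+$, and
\begin{equation}\label{eq:RH}
(\beta^--b)\,g_b(p^-)=(\beta^+-b)\,g_b(p^+)\qquad(b\notin\mathcal A).
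\end{equation}
\end{lemma}

\begin{proof}
By the Rankine--Hugoniot relations, $J_i:=p_i^\pm(a_i-\beta^\pm)$ does not depend on the sign. Both sides of (\ref{eq:RH}) equal
\[
\phi(b):=1-\sum_{i:\,J_i\ne0}\frac{J_i}{a_i-b}.
\]
Suppose $\beta^+<\beta^-$. If $J_i\neq0$, then $a_i\notin[\beta^+,\beta^-]$, and $J_i/(a_i-b)$ is positive and strictly convex on this interval. So $\phi$ is strictly concave there, or identically one. Also $\phi(\beta^\pm)=1-\sum_{J_i\ne0}p_i^\pm\ge0$. Hence $\phi>0$ inside the interval, and
\[
(F-\sigma S)\Big|_{p^-}^{p^+}
=\sum_{J_i\ne0}J_i\log\frac{p_i^+}{p_i^-}+\beta^--\beta^+
=\int_{\beta^+}^{\beta^-}\phi(b)\,db>0 .
\]
This contradicts (\ref{eq:S}).
\end{proof}

\subsection{A maximum principle}

Let $i<j$. We say that $Y=(\tau,m)\in\R^{n+2}$ has an \emph{$(i,j)$-hump} if
\[
m_i>0>m_j,\qquad m_l=0\ \ (i<l<j),\qquad G_b(Y)<0\ \ (a_i<b<a_j).
\]
Then $G_b(Y)\to-\infty$ at both ends of $(a_i,a_j)$, so it has a negative maximum in between. Define the linear forms
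\[
L_b(\tau,m):=(b-a_i)(a_j-b)\Big(\tau+\sum_{l\le i\text{ or }l\ge j}\frac{m_l}{a_l-b}\Big),
\]
extended continuously to $b\in[a_i,a_j]$. Then $Y$ has an $(i,j)$-hump if and only if $m_l=0$ for $i<l<j$ and $\max_bL_b(Y)<0$.

Humps are \emph{stable} in the following sense. If $Y$ has an $(i,j)$-hump, then every $Y'=(\tau',m')$ close to $Y$ has an $(i',j')$-hump with $i\le i'<j'\le j$. To see this, choose two consecutive nonzero entries $m'_{i'}>0>m'_{j'}$ among $m'_i,\dots,m'_j$. On $(a_{i'},a_{j'})$, the terms of $G_b(Y')$ that appear in $L_b$ sum to at most a fixed negative constant. Each remaining term is either negative or uniformly small.

\begin{lemma}\label{lem:max}
Let $H$ be admissible, with initial profile $p^0$. Let $X^*=(t^*,H^*)\in\R^{n+2}$, where $H^*_l=0$ whenever $H^0_l(1)=0$. Suppose that $X^*-X(Q)$ has an $(i,j)$-hump for some $Q\in[0,T]\times\R$. Then for some $y$ the vector $X^*-X(0,y)$ has an $(i',j')$-hump with $i\le i'<j'\le j$.
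\end{lemma}

\begin{proof}
Suppose not. Passing to a subinterval, we may assume that no $X^*-X(Q)$ has a hump on a proper subinterval of $[i,j]$. Let $O$ be the set of $Q$ for which $X^*-X(Q)$ has an $(i,j)$-hump. It is nonempty and does not meet $\{t=0\}$. By stability it is open in $[0,T]\times\R$. On $O$ we have $H_i<H^*_i$ and $H_j>H_j^*$. A species of zero total mass has $H_l\equiv0$, so $i$ and $j$ have positive mass. Hence $O$ is bounded.

Put
\[
\Psi(Y):=\min_{a_i\le b\le a_j}L_b(Y-X^*).
\]
Then $\Psi(X)>0$ on $O$, and $\Psi(X)=0$ on its relative boundary. The species $l$ with $i<l<j$ are absent in $O$. They are therefore absent in all the blow-ups below.

\emph{Step 1: a growing maximum.} Let $\Psi_\eps$ be a mollification of $\Psi$ with $|\Psi_\eps-\Psi|\le\eps$, where $3\eps<\sup_O\Psi(X)$. Let $u:=\max(\Psi_\eps(X),2\eps)$ on $O$, and $u:=2\eps$ elsewhere. Then $M(t):=\max_xu(t,x)$ is Lipschitz. It equals $2\eps$ at $t=0$ and exceeds $2\eps$ at some later time. So on a set of times of positive measure, $M>2\eps$ and $M'>0$.

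Apply Lemma \ref{lem:blow}(b) to the leftmost maximizer on this set. We obtain a point $P\in O$, at whose time $\lambda:=M'>0$, and a blow-up $(\tilde H,\tilde D)$ at $P$. Let $L$ be the differential of $\Psi_\eps$ at $X(P)$. Since $u\le M$, with equality on the graph of the maximizer,
\[
v:=L(\tilde X)-\lambda t\le0\ \text{ in }\R^2,\qquad
v=0\ \text{ on }\{0\}\cup\operatorname{supp}\tilde D .
\]

The form $L$ is an average $\int L_b\,\alpha(db)$, where $\alpha$ is a probability measure on $[a_i,a_j]$. Let $p\in\Delta$ have $p_l=0$ for $i<l<j$. Then $g_b(p)$ is strictly increasing on all of $(a_i,a_j)$. So it has there the sign of $b-w$, for some $w=w(p)\in[a_i,a_j]$. By (\ref{eq:GK}), for every $\sigma\in\R$,
\begin{equation}\label{eq:key}
L\big(1,\sigma p-f(p)\big)=\int(\sigma+\ba-b)L_b(0,p)\,\alpha(db)\le(\sigma+\ba-w)\,L(0,p).
\end{equation}
In particular, the left side is nonpositive for one of the choices $\sigma=\pm V$.

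\emph{Step 2: a Lipschitz curve of maxima.} Let $v(t,x)=0$. For $s\le t$ put
\[
m(s):=\max\{v(s,y):|y-x|\le V(t-s)\}.
\]
We claim that $m\equiv0$. Suppose that $m(s)<0$, that $m'(s)$ exists, and that the maximum is attained at $Q$. Then $Q\notin\operatorname{supp}\tilde D$. By Lemma \ref{lem:liouville}, a blow-up at $Q$ has a constant density $p$. Choose $\sigma=\pm V$ as after (\ref{eq:key}). Along the blow-up sequence,
\[
m(s-\rho)\ge v\big(Q-\rho(1,\sigma)\big)\ge m(s)+\lambda\rho+o(\rho).
\]
So $m'\le-\lambda$ a.e.\ on $\{m<0\}$. Since $m$ is Lipschitz and $m(t)=0$, the claim follows.

Start at the origin and use the claim repeatedly, with time steps tending to zero. The Arzel\`a--Ascoli theorem gives a Lipschitz $\gamma:[-1,0]\to\R$ with $v(t,\gamma(t))=0$.

\emph{Step 3: a forbidden shock.} Apply Lemma \ref{lem:blow}(b) to $\gamma$, at a time where $\gamma$ and $\tilde H(t,\gamma(t))$ are differentiable. The new blow-up $(\hat H,\hat D)$ is linear on a line $x=\sigma t$, and this line carries $\hat D$. By Lemma \ref{lem:liouville}, its density equals constants $p^-$ and $p^+$ on the two sides. The function $L(\hat X)-\lambda t$ is nonpositive and vanishes on the line. Therefore
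\[
L(0,p^-)\ge0\ge L(0,p^+),\qquad L\big(1,\sigma p^\pm-f(p^\pm)\big)=\lambda>0 .
\]
By (\ref{eq:key}) and Lemma \ref{lem:shock},
\[
w(p^-)<\beta^-\le\beta^+<w(p^+).
\]
Take $b\notin\mathcal A$ strictly between $w(p^-)$ and $\beta^-$. Then the left side of (\ref{eq:RH}) is positive and the right side is negative. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:count}
If $m\ne0$ and $\sum_im_i=0$, then $(0,m)$ or $(0,-m)$ has a hump.
\end{lemma}

\begin{proof}
The rational function $b\mapsto G_b(0,m)$ has $k\ge2$ poles. Its numerator has degree at most $k-2$, because $\sum_im_i=0$. So it has no zero in at least one of the $k-1$ intervals between consecutive poles. After a change of sign if necessary, it is negative on that interval. This is a hump.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:unique}]
For any solution, any $t>0$ and any $x,y$, put $Y:=X(t,x)-X(0,y)$. For $b\in[a_0,a_n]$ we have $k_-\ge V^{-2}$. So (\ref{eq:harnack}) gives
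\begin{equation}\label{eq:crit}
G_b(Y)\ge-\frac{V^2}{4t}\big(\partial_bG_b(Y)\big)^2 .
\end{equation}
By continuity this holds at every $b\in[a_0,a_n]$ that is not a pole. Thus $G_b(Y)$ has no negative critical value there, and $Y$ has no hump.

Now let $H$ and $H'$ be admissible, with the same initial profile, and suppose $H(P)\ne H'(P)$. By Lemma \ref{lem:count}, after interchanging them if necessary, $X'(P)-X(P)$ has a hump. By Lemma \ref{lem:max} with $X^*=X'(P)$, so does
\[
X'(P)-X(0,y)=X'(P)-X'(0,y)
\]
for some $y$. This contradicts (\ref{eq:crit}) for $H'$.
\end{proof}

\subsection{Entropy solutions}

\begin{proof}[Proof of Proposition \ref{prop:lax}]
Existence follows by the standard vanishing viscosity argument. Solve
\[
\pt p^\eps+\px f(p^\eps)=\eps\px^2p^\eps
\]
on $\T$, with smooth positive data tending to $p^0$ in $L^1$. Each $p_i^\eps$ solves a linear parabolic equation, so $p^\eps$ stays in the interior of $\Delta$. The balance equation for $S$ gives $\eps\iint|\px p^\eps|^2\le C$. The left sides of (\ref{eq:S}) and (\ref{eq:g}) are at most $\eps\px^2S(p^\eps)$ and $\eps\px^2|g_b(p^\eps)|$, respectively. By Murat's lemma and Lemma \ref{lem:comp}(b), a subsequence converges in $L^1$. Its limit gives an entropy solution.

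Now let $H$ be any entropy solution. Let $D_b\ge0$ be minus the left side of (\ref{eq:g}). Choose a dense sequence $b_k\notin\mathcal A$ and weights $\eps_k>0$ such that $D:=\sum_k\eps_kD_{b_k}$ is locally finite. We show that $(H,D)$ has the touching property.

Suppose that (\ref{eq:touch}) fails for some transversal $L$ and every $\eta$. Rescale the offending squares to $B_1(0)$. By Murat's lemma and Lemma \ref{lem:comp}(b), a subsequence converges to a solution with $X(0)=0$, $L(X)\le0$, and $D_b=0$ for all $b\notin\mathcal A$. Rescale this solution at the origin and use the same compactness. We get a solution on $\R^2$ with the same three properties. It suffices to prove that its density is constant. Then $L(X)$ is linear and nonpositive, hence zero, contrary to transversality.

Fix $b$. Since $D_b=0$, the positive and negative parts of $g_b$ satisfy
\[
\pt g_b^\pm+\px\big((b-\ba)g^\pm_b\big)=0 .
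\]
Let $\Gamma^\pm(t,\zeta)$ be their Lipschitz potentials, written in the coordinates $(t,\zeta)$. As in (\ref{eq:HJ}),
\[
\Gamma^\pm_\zeta=g_b^\pm/g_b',\qquad \Gamma^\pm_t=\pm g'_b\,(\Gamma^\pm_\zeta)^2 .
\]
So $\Gamma^+$ and $-\Gamma^-$ satisfy (\ref{eq:harnack}). If one of them is constant on the line $\zeta=0$, then it is constant everywhere, and $g_b$ has one sign.

Otherwise there are $t_1<t_2$ with
\[
\Gamma^+(t_1,0)<\Gamma^+(t_2,0),\qquad \Gamma^-(t_2,0)<\Gamma^-(t_1,0).
\]
Consider the rhombus with vertices $(t_1,0)$, $(t_2,0)$ and $(\frac{t_1+t_2}2,\pm R)$. We have $|\Gamma_t^\pm|\le C\Gamma^\pm_\zeta$. So for large $R$ both functions are nondecreasing in $\zeta$ along each side. The map $(\Gamma^+,\Gamma^-)$ therefore sends the four sides, in cyclic order, to the left of, above, to the right of, and below the rectangle
\[
\big(\Gamma^+(t_1,0),\Gamma^+(t_2,0)\big)\times\big(\Gamma^-(t_2,0),\Gamma^-(t_1,0)\big).
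\]
By the Poincar\'e--Miranda theorem, the image of the rhombus contains this rectangle. But the Jacobian of the map vanishes a.e., since $g_b^+g_b^-=0$. This contradicts the area formula.

Thus $g_b$ has one sign for every $b$, and ($*$) completes the proof.
\end{proof}

\section{End of proof}\label{s:end}

Part (i) of the Theorem follows from Propositions \ref{prop:unique} and \ref{prop:lax}.

For part (ii), first take deterministic initial configurations. Every attainable function has initial profile $p^0$. By Propositions \ref{prop:micro}--\ref{prop:lax} it equals the entropy solution $H$. So every other point of $\mathcal K$ has a neighbourhood of exponentially small probability. Compactness of $\mathcal K$ and (\ref{eq:tight}) give the exponential bound. This holds for every sequence of configurations with the given profile. The case of random initial data follows by conditioning on the initial configuration.

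For part (iii), put $R_y(b):=G_b\big(X(t,x)-X(0,y)\big)$. For $m=H(t,x)$, formula (\ref{eq:HL}) says that
\[
\inf_y\sup_{b\in I_k}R_y(b)=0 .
\]
To prove ``$\le$'', let $X^*:=X(t,x)+\eps(-1,e_{k-1}-e_k)$. Then $X^*-X(t,x)$ has a $(k-1,k)$-hump. By Lemma \ref{lem:max}, so does $X^*-X(0,y_\eps)$ for some $y_\eps$. The sign conditions in the definition of a hump keep $y_\eps$ bounded as $\eps\to0$. At a limit point $y$ we get $R_y\le0$ on $I_k$.

To prove ``$\ge$'', suppose $\sup_{I_k}R_y<0$. By (\ref{eq:crit}), $R_y'$ has no zero in $I_k$. Say $R_y'>0$; the other case is symmetric. Then $a_k$ is not a pole of $R_y$, that is, $H_k(t,x)=H^0_k(y)$. Fix $b_1\in I_k$ and take $y'$ slightly larger than $y$. Since $H^0_k$ is strictly increasing, $R_{y'}(b)\to-\infty$ as $b\uparrow a_k$. Also $R_{y'}<0$ on $[b_1,a_k)$ and $R'_{y'}(b_1)>0$. So $R_{y'}$ has a negative critical value, contrary to (\ref{eq:crit}).

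Finally, let $m\ne m'$ have the same sum. By Lemma \ref{lem:count}, on some $I_k$ the function $G_b(0,m-m')$ has one sign and is bounded away from zero. So $m$ and $m'$ cannot both satisfy (\ref{eq:HL}) for that $k$. The Theorem is proved.

Part (i) of the Corollary follows by summation by parts, first for smooth $\varphi$ and then by approximation. For part (ii), choose $\delta_N\to0$ with $\prob(\mathcal E_N)\to1$. Lemma \ref{lem:le} and the chain rule for entropy give the assertion for the conditioned laws. These differ from $\mu^N_t$ by $o(1)$ in total variation. So the two entropies differ by $o(N)$, uniformly in $t$.

\end{document}
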